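\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\maxF}{\textsf{Max-CSP}(\cF)}
\newcommand{\val}{\mathsf{val}}
\newcommand{\corr}{\mathsf{corr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\old}{\operatorname{old}}
\newcommand{\eps}{\varepsilon}

\title{Quantum streaming approximability of all bounded-degree CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

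\begin{document}
\maketitle

\begin{abstract}
A finite family $\cF$ of predicates defines a constraint satisfaction problem $\maxF$. Its $(\gamma,\beta)$-approximation version asks whether at least a $\gamma$ fraction, or at most a $\beta$ fraction, of the constraints can be satisfied. For a few such problems, one-pass quantum streaming algorithms are known to use exponentially less space than classical ones.

We classify the one-pass quantum space complexity of all these problems on bounded-degree instances. For every $\cF,\gamma,\beta$ and every integer $t\ge1$, either (1) the problem can be solved with $O(n^{1-1/t}\log n)$ qubits under every constant degree bound, or (2) for every $\eps>0$ its $(\gamma-\eps,\beta+\eps)$ version needs $\Omega(n^{1-1/(t+1)})$ qubits under some constant degree bound. The case $t=1$ is a dichotomy between $O(\log n)$ and $\Omega(\sqrt n)$ qubits. Every exponent $1-1/t$ occurs. In case (1), $O(n^{1-1/(2t)}\log n)$ classical bits also suffice, and this is tight.

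The optimal algorithms count small ordered trees. The lower bounds hold against all one-pass algorithms. They rest on a factorization of the first Fourier level of an arbitrary $s$-qubit channel through states that record at most $2s$ input coordinates.
\end{abstract}

\section{Introduction}

This paper determines how much memory a one-pass quantum streaming algorithm needs in order to approximate a constraint satisfaction problem (CSP) of bounded degree. We define the problems and the model, review what was known, and then state the results.

\subsection{CSPs}

Fix integers $q,k\ge2$ and a family $\cF$ of predicates $f:[q]^k\to\{0,1\}$. Predicates of smaller arity are padded with arguments that they ignore. A \emph{constraint} applies some $f\in\cF$ to an ordered tuple of $k$ distinct variables. An \emph{instance} $\Psi$ of $\maxF$ is a sequence of $m\ge1$ constraints on $n$ variables, with repetitions allowed. Its value $\val(\Psi)$ is the largest fraction of its constraints that one assignment satisfies. Its \emph{degree} is the largest number of constraints containing any one variable.

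For $0\le\beta<\gamma\le1$, the problem $(\gamma,\beta)$-$\maxF$ is to accept when $\val(\Psi)\ge\gamma$ and to reject when $\val(\Psi)\le\beta$. An \emph{$\alpha$-approximation} outputs a number between $\alpha\val(\Psi)$ and $\val(\Psi)$.

\subsection{Quantum streaming algorithms}

A one-pass quantum streaming algorithm knows $n$ and holds $s$ qubits. The constraints arrive in an adversarial order. When a constraint arrives, the algorithm applies to its memory a channel determined by that constraint. At the end it measures, and it must be correct with probability at least $2/3$. Classical memory counts towards $s$.

Our lower bounds also allow a free random choice of algorithm, so they cover all classical streaming and sketching algorithms. Constants in asymptotic notation may depend on all fixed parameters, including the degree bound.

\subsection{Past work}

Chou, Golovnev, Sudan and Velusamy \cite{CGSV21} proved a dichotomy between $O(\log n)$ and $\Omega(\sqrt n)$ space for classical \emph{sketching} algorithms on Boolean CSPs. They later extended it to all finite CSPs \cite{CGSV24}. They asked what happens for general streaming algorithms, and what happens above $\sqrt n$ space.

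Space above $\sqrt n$ does not help for Max-CUT until it is linear \cite{KKS15,KK19}. It does help for Max-DICUT. There the best ratio in $o(\sqrt n)$ space is $4/9$ \cite{CGV20}, space $\widetilde O(\sqrt n)$ gives more than $0.48$ \cite{SSSV23}, and sublinear space gives ratios approaching $1/2$, as first shown for bounded degree in \cite{SSSV25}. For general $\cF$, the integrality ratio $\alpha_{\rm LP}$ of the basic linear program is the classical threshold for many passes and small space \cite{FMW26a}. It is also the threshold for one pass and sublinear space \cite{ABF26,FMW26b,STV26}.

Quantum results have concerned individual problems. Kallaugher and Parekh \cite{KP22} showed that beating $1/2$ for Max-CUT takes $\Omega(n)$ qubits, and Arunachalam and Doriguello \cite{AD24} proved lower bounds for unique games on hypergraphs. Kallaugher, Parekh and Voronova \cite{KPV24} achieved ratio $0.4844$ for Max-DICUT with polylogarithmically many qubits, an exponential saving. They then isolated the quantum part of their algorithm as a data structure, the \emph{pair sketch} \cite{KPV25}. Their approach has been carried over to Max-$k$SAT; see \cite{kSAT26} and the work of Wang and Yang cited there. We know of no earlier classification in the quantum model.

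The closest communication results concern hidden matching \cite{BJK04,GKKRW09} and its version with hyperedges of size $k$. The latter needs $\Omega(n^{1-1/k})$ classical bits \cite{VY11}. Matrix hypercontractivity \cite{BRW08} gives a lower bound of $\Omega(n^{1-2/k})$ qubits \cite{SWY12}. Doriguello and Montanaro \cite{DM20} studied the same two-player problem with other functions in place of parity.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every $\cF$, every $0\le\beta<\gamma\le1$ and every integer $t\ge1$, at least one of the following holds.
\begin{enumerate}
\item For every $D$, $(\gamma,\beta)$-$\maxF$ on instances of degree at most $D$ has a one-pass quantum algorithm with $O(n^{1-1/t}\log n)$ qubits. It also has a one-pass classical algorithm with $O(n^{1-1/(2t)}\log n)$ bits.
\item For every $0<\eps<(\gamma-\beta)/2$ there is a $D$ such that every one-pass quantum algorithm for $(\gamma-\eps,\beta+\eps)$-$\maxF$ on instances of degree at most $D$ uses $\Omega(n^{1-1/(t+1)})$ qubits.
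\end{enumerate}
\end{theorem}

The lower bound at level $t$ meets the upper bound at level $t+1$. So, up to an arbitrarily small change in the gap, the only space exponents below $1$ are $0,\frac12,\frac23,\frac34,\dots$. In particular, whatever $o(\sqrt n)$ qubits can achieve on bounded-degree instances can be achieved with $O(\log n)$ qubits, and with $O(\sqrt n\log n)$ classical bits. Our algorithms use quantum memory only through the operations of the pair sketch. That data structure therefore accounts for the optimal quantum exponent of every one of these problems.

For approximation ratios the theorem takes the following form.

\begin{corollary}\label{cor:ratio}
Suppose that every predicate in $\cF$ is satisfiable. There are numbers $\alpha_1\le\alpha_2\le\dots\le\alpha_{\rm LP}$ such that the following hold for all $t$ and all $\eps>0$.
\begin{enumerate}
\item For every constant degree bound, $O(n^{1-1/t}\log n)$ qubits suffice for an $(\alpha_t-\eps)$-approximation.
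\item For some constant degree bound, an $(\alpha_t+\eps)$-approximation needs $\Omega(n^{1-1/(t+1)})$ qubits.
\end{enumerate}
\end{corollary}

Hence beating $\alpha_{\rm LP}$ by a constant takes $n^{1-o(1)}$ qubits, for every CSP. The classical algorithm of \cite{ABF26} achieves $\alpha_{\rm LP}-\eps$ in space $n^{1-\Omega_\eps(1)}$ with no degree bound. So on arbitrary instances, $\alpha_{\rm LP}$ is exactly the threshold for $n^{1-\Omega(1)}$ qubits.

Section~\ref{sec:examples} shows that all the exponents in Theorem~\ref{thm:main} are tight. It gives a Boolean CSP of arity $k$ with quantum complexity $\widetilde\Theta(n^{1-1/\lceil k/2\rceil})$ and classical complexity $\widetilde\Theta(n^{1-1/k})$. For odd $k$ this lower bound is polynomially stronger than the bound $n^{1-2/k}$ that hypercontractivity yields. It also gives a CSP whose classical and quantum complexities are both $\widetilde\Theta(\sqrt n)$.

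\subsection{Contrast with the classical sketching dichotomy}

As in \cite{CGSV21}, our criterion asks whether two compact sets of statistics intersect, one coming from instances of high value and one from instances of low value. There the statistics are $k$ marginals. Here they are densities of ordered trees, because a general streaming algorithm can exploit the order of arrival.

The lower bound must also be proved differently. The two-player bound behind \cite{CGSV21} is false for quantum messages, since it includes hidden matching.

The theorem of \cite{CGSV21} has three features that ours lacks. Its algorithms need no degree bound, its criterion is decidable, and its lower bound preserves perfect completeness.

\subsection{Overview of our analysis}

\paragraph{Algorithms that count trees.}
Consider counting copies of a fixed tree whose edges arrive in a prescribed order. An edge that precedes all its neighbors is a \emph{source}. A classical algorithm can sample sources at rate $p$ and follow them forward in time. It then finds a copy with $r$ sources with probability $p^r$.

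A quantum algorithm can follow all sources at once, each with amplitude $\sqrt p$. Interference then detects two of them for a single factor of $p$. This works only if the superposition remembers nothing about a source except one current vertex. We call a source \emph{thin} if one vertex is enough until it meets the rest of the tree, and \emph{thick} otherwise. The \emph{rank} of a tree is the number of thick sources plus half the number of thin sources, rounded up. Trees of rank $t$ can be counted with $p\approx n^{-1/t}$.

\paragraph{Lower bounds via a communication game.}
We show that nothing better is possible. Each edge of the tree becomes a player holding a signed matching, and the goal is to correlate with the products of signs along hidden copies of the tree. Theorems on completely bounded maps let us replace the channel of each source player by two bounded operators that record at most $2s$ of its input coordinates. One acts on the ket and one on the bra. We bound the resulting inner product from either side by a second-moment computation. A thin source gains a factor $s/n$ on one side, and a thick source gains two such factors in total. The better side gives exactly the rank.

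\paragraph{From statistics to hard instances.}
Suppose that trees of rank at most $t$ fail to separate high value from low value. This yields two instances that agree \emph{approximately} on \emph{finitely many} trees. A lower bound needs exact agreement on all trees of that rank. We lift both instances and reschedule them onto a constant number $T$ of time steps, where $T$ does not depend on the instances. A random schedule obtained from Ramsey's theorem does this while nearly preserving the value and while rescaling each tree density by a fixed constant. Only finitely many relevant trees remain, and adding a few small components makes their counts equal. Inclusion--exclusion then reduces the streaming problem to the game.

\subsection{Future questions and work}

\begin{enumerate}
\item Can the degree bound be removed from the algorithms? The obstacle is that a superposition passing through a variable does not learn that variable's degree.
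\item What is $\alpha_1$ for Max-DICUT?
\item Can the constants be made reasonable? Our use of Ramsey's theorem makes them very large.
\end{enumerate}

\subsection{Structure of the rest of the paper}

Section~\ref{sec:results} gives the criterion and the examples. Section~\ref{sec:prelim} lists the known results that we use. Section~\ref{sec:alg} contains the algorithm. Section~\ref{sec:lb} derives the streaming lower bound from two communication bounds, which are proved in Sections~\ref{sec:many} and~\ref{sec:trees}.

\section{Our Results}\label{sec:results}

\subsection{Key definitions}

A \emph{pattern} is an instance without isolated variables. We call its variables \emph{vertices} and its constraints \emph{edges}. It is connected, or a tree, if its vertex--edge incidence graph is.

Let $u$ be a vertex of an edge $e$. We say that $u$ is \emph{old} at $e$ if it lies in an earlier edge, and \emph{live} at $e$ if it lies in a later edge. If $u$ is old at $e$, the last edge before $e$ that contains $u$ is the \emph{predecessor} of $e$ at $u$. An edge is a \emph{source} if it has no old vertex, and a \emph{junction} if it has at least two.

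\begin{definition}[Rank]\label{def:rank}
Let $H$ be a tree with at least two sources. Start a walk at a source. While the current edge is not a junction and has exactly one live vertex, move to the next edge containing that vertex. The source is \emph{thin} if the walk stops at a junction, and \emph{thick} otherwise. The edges that the walk leaves behind form the \emph{trail} of the source. If a tree has only one source, we declare that source thick.

A tree with $c_1$ thin sources and $c_2$ thick sources has \emph{rank} $c_2+\lceil c_1/2\rceil$.
\end{definition}

When the walk enters an edge that is not a junction, it does so through the only old vertex of that edge. Three facts follow by induction along the walk.
\begin{itemize}
\item Different trails have no edge in common.
\item A nonempty trail meets the rest of $H$ in a single vertex, namely the one through which the walk enters its final edge. At that vertex the trail precedes all other edges.
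\item If the final edge is not a junction, then it has at least two live vertices. Indeed, if it had none, the walk would have covered all of $H$.
\end{itemize}
All these notions depend only on the relative order of edges that share a vertex. A tree of rank $t$ has at most $2t$ sources.

A \emph{homomorphism} from $H$ to $\Psi$ maps vertices to variables and edges to constraints. It preserves predicates and positions in tuples. Whenever $e$ precedes $e'$ and shares a vertex with it, the image of $e$ must strictly precede the image of $e'$. Write $\hom(H,\Psi)$ for the number of homomorphisms. Write $\Psi^B$ for the instance in which every constraint of $\Psi$ is repeated $B$ times consecutively.

\begin{definition}[Statistics of Yes/No instances]
For an instance $\Psi$ with $m$ constraints, let
\[
\mu_t(\Psi)=\bigl(\hom(H,\Psi^B)/m\bigr)_{H,B},
\]
where $H$ ranges over trees of rank at most $t$ and $B$ over positive integers. Let $K^Y_\gamma(t,D)$ be the closure, in the product topology, of the set of all $\mu_t(\Psi)$ with $\Psi$ of degree at most $D$ and value at least $\gamma$. Define $K^N_\beta(t,D)$ in the same way with value at most $\beta$.
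\end{definition}

For fixed $D$ each coordinate is bounded, so both sets are compact.

\subsection{Results on quantum streaming algorithms}

\begin{theorem}[Classification]\label{thm:detailed}
Fix $\cF$, $\beta<\gamma$, $t$ and $D$.
\begin{enumerate}
\item If $K^Y_\gamma(t,D)\cap K^N_\beta(t,D)=\emptyset$, then $(\gamma,\beta)$-$\maxF$ in degree at most $D$ can be solved in one pass with $O(n^{1-1/t}\log n)$ qubits, and also with $O(n^{1-1/(2t)}\log n)$ classical bits.
\item Otherwise, for every $0<\eps<(\gamma-\beta)/2$ there is a $D'$ such that $(\gamma-\eps,\beta+\eps)$-$\maxF$ in degree at most $D'$ needs $\Omega(n^{1-1/(t+1)})$ qubits.
\end{enumerate}
\end{theorem}

Part (1) is proved in Section~\ref{sec:alg} and Part (2) in Section~\ref{sec:lb}. Theorem~\ref{thm:main} follows by asking whether the two sets are disjoint for every $D$.

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
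Let $\alpha_t$ be the infimum of $\beta/\gamma$ over the pairs $\beta\le\gamma$ whose two sets intersect for some $D$. This is nondecreasing in $t$, and the lower bound is immediate from Part (2).

For the upper bound we use the grid argument of \cite{CGSV21}. Run the algorithm of Part (1), with reduced error, for all pairs with $\beta/\gamma<\alpha_t$ in a fine finite grid. Output the largest $\beta$ belonging to an accepted pair, or $0$ if there is none. All values are at least $q^{-k}$, so a fine enough grid gives ratio $\alpha_t-\eps$.

It remains to show that $\alpha_t\le\alpha_{\rm LP}$. The basic LP chooses a distribution on $[q]$ for each variable, and for each constraint a distribution on $[q]^k$ with those marginals. Its optimum $\mathsf{LP}(\Psi)$ is the largest average probability of satisfaction, and $\alpha_{\rm LP}=\inf_\Psi\val(\Psi)/\mathsf{LP}(\Psi)$.

Take an optimal solution for $\Psi$ with common denominator $R$. Make $R$ copies of each variable, and give them values in the proportions of its distribution. Replace each constraint, in place, by $R$ disjoint constraints on these copies that realize its distribution. The new instance $\Psi'$ has the same degree as $\Psi$, and $\val(\Psi')\ge\mathsf{LP}(\Psi)$. Every homomorphism from a tree to $\Psi^B$ has exactly $R$ lifts to $(\Psi')^B$. Thus $\mu_t(\Psi')=\mu_t(\Psi)$, and so $\alpha_t\le\val(\Psi)/\mathsf{LP}(\Psi)$.
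\end{proof}

\subsection{Examples}\label{sec:examples}

Both examples have an unsatisfiable tree $H$ whose proper subpatterns are satisfiable. Let $X$ be the number of homomorphisms from $H$ to the input, summed over all relative orders of adjacent edges of $H$. The image of each homomorphism contains a violated constraint. In the other direction, the minimal assignment described below violates at most $X$ constraints. So in bounded degree $X=\Theta((1-\val)m)$. For every $\beta<1$ and every $\gamma$ close enough to $1$, estimating $X$ by Lemma~\ref{lem:count} therefore solves the gap problem.

For the lower bound, fix an order of $H$ with rank $t\ge2$, and use positions in that order as times. Let $G$ be the disjoint union of the subpatterns that omit an odd number of edges of $H$. Let $G'$ be the disjoint union of those that omit an even number. Every proper subpattern of $H$ occurs equally often in $G$ and $G'$, and $\val(G)=1>\val(G')$. Lemma~\ref{lem:hybrid} gives a lower bound of $\Omega(n^{1-1/t})$ qubits, in degree two, whenever $\val(G')<\beta<\gamma<1$.

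\paragraph{Example 1 (every exponent occurs).}
Let $\cF$ consist of the Boolean predicates ``$x=1$'' and $\mathrm{NAND}_k$. The tree $H$ is one NAND constraint with a unary constraint on each of its variables. The minimal assignment sets a variable to $1$ only if a unary constraint asks for it. Every order of $H$ has at most $k$ sources and rank at most $\lceil k/2\rceil$, with equality when the unary constraints come first. The quantum complexity is thus $\widetilde\Theta(n^{1-1/\lceil k/2\rceil})$.

The classical complexity is $\widetilde\Theta(n^{1-1/k})$. The lower bound comes from hidden hypermatching \cite{VY11}. Alice's random bits say which unary constraints are present, and Bob's parity bits say which NAND constraints are present.

\paragraph{Example 2 (no quantum speedup at $\sqrt n$).}
Give each variable $v$ three bits $(a_v,b_v,c_v)$. Use the four predicates
\[
a_u=1,\qquad a_u\le b_v,\qquad b_v\le c_w,\qquad c_w=0.
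\]
As written they form a path $H$. The minimal assignment sets a bit to $1$ only if constraints of the first three kinds force it. Every order of $H$ has at most two sources, so $O(\sqrt n\log n)$ classical bits suffice. If the first and third edges arrive before the other two, then the first is a thin source and the third is a thick source. The rank is two, so $\Omega(\sqrt n)$ qubits are necessary.

\section{Preliminaries}\label{sec:prelim}

We write $M_d$ for the $d\times d$ complex matrices, $\|\cdot\|$ for the operator or Euclidean norm, and $\|\cdot\|_1$ for the trace or $\ell_1$ norm. Channels do not increase the trace norm. The adjoint of a channel has the form $O\mapsto U^\dagger(O\otimes I)U$ for an isometry $U$.

\subsection{Concentration inequalities}

\begin{lemma}[{\cite[Theorem 4.1.1]{Tro15}}]\label{lem:khintchine}
If $O_1,\dots,O_N\in M_d$ have norm at most $1$ and $x$ is uniform in $\{-1,1\}^N$, then $\E\|\sum_i x_iO_i\|\le\sqrt{2N\ln(2d)}$.
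\end{lemma}

\begin{lemma}[Azuma's inequality for permutations; see \cite{McD89}]\label{lem:azuma}
Let $X$ be a function of independent uniform permutations of total length at most $\ell$. If one transposition changes $X$ by at most $c$, then $\Pr[|X-\E X|>\lambda]\le2\exp(-\lambda^2/(2c^2\ell))$.
\end{lemma}

\subsection{Completely bounded maps}

The next statement combines Smith's lemma, Wittstock's extension theorem and the representation theorem for completely bounded maps \cite[Proposition 8.11, Theorems 8.2 and 8.4]{Pau02}.

\begin{theorem}\label{thm:cb}
Let $\mathcal S$ be a linear subspace of $M_{d'}$, and let $\Theta:\mathcal S\to M_d$ be linear. Suppose that $\mathrm{id}_{M_d}\otimes\Theta$ has norm at most $c$ with respect to operator norms. Then there are a Hilbert space $\mathcal E$ and operators $V,W:\C^d\to\C^{d'}\otimes\mathcal E$, each of norm at most $\sqrt c$, such that $\Theta(X)=V^\dagger(X\otimes I)W$ for all $X\in\mathcal S$.
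\end{theorem}

\section{A Quantum Streaming Algorithm for Max-CSP}\label{sec:alg}

The algorithm for $\maxF$ is a finite number of parallel runs of the following estimator.

\begin{lemma}\label{lem:count}
Let $H$ be a tree with $r$ sources and rank $t$, and fix $D$ and $\delta>0$. On instances of degree at most $D$, one pass and $O(n^{1-1/t}\log n)$ qubits suffice to estimate $\hom(H,\Psi)$ within $\delta m$, with probability at least $1-\delta$. Classically, $O(n^{1-1/r}\log n)$ bits suffice.
\end{lemma}

\subsection{Algorithm}

\paragraph{The memory.}
We use a Poisson number of copies of the pair sketch of \cite{KPV25}. To represent a real vector $a$ with $\mathrm{poly}(n)$ coordinates, called \emph{cells}, hold $\mathrm{Poisson}(\|a\|^2)$ registers, each in the state $a/\|a\|$. An orthogonal map is applied to $a$ by applying it to every register.

To \emph{read} cell $i$, measure whether each register is in state $|i\rangle$, discard those that are, and return their number. By Poisson thinning, this number is $\mathrm{Poisson}(a_i^2)$. Independently of it, the surviving registers represent $a$ with $a_i$ set to zero. This description therefore stays valid through any adaptive sequence of operations.

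Fix $p\in(0,1]$. Between operations every cell is either \emph{empty}, with value $0$, or \emph{full}, with value $\sqrt p$. We need three operations.
\begin{itemize}
\item To \emph{move} cell $i$ to cell $j$, read $j$ and then swap the two cells.
\item To \emph{test} one cell, read it and divide the result by $p$.
\item To \emph{test} a pair $i,j$, replace their values by $(a_i\pm a_j)/\sqrt2$. Read both, obtaining $P_+$ and $P_-$, and return $(P_+-P_-)/(2p)$.
\end{itemize}
The outcome $M$ of a test satisfies
\begin{equation}\label{eq:test}
\E|M|\le1,\qquad \E M^2\le2/p,\qquad \Pr[M\ne0]\le2p.
\end{equation}
If all tested cells are full, then $\E M=1$. Otherwise $M$ and $-M$ have the same distribution. A \emph{coin} returns $1/p$ with probability $p$ and $0$ otherwise. It also has mean $1$ and satisfies \eqref{eq:test}.

\paragraph{Preprocessing.}
Let $H$ have $h$ edges. We convert $\Psi$ online into a stream whose variables are pairs $(v,u)$, where $v$ is a variable of $\Psi$ and $u$ is a vertex of $H$. When a constraint on $(v_1,\dots,v_k)$ arrives, go through the edges $e=(u_1,\dots,u_k)$ of $H$ that have the same predicate, in \emph{reverse} order. For each one, independently with probability $\theta$, emit a constraint on $((v_1,u_1),\dots,(v_k,u_k))$ with \emph{role} $e$.

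The emitted stream has bounded degree. A \emph{copy} of $H$ in it is the image of a homomorphism that sends each edge $e$ to a constraint with role $e$. For $\theta=1$, copies correspond exactly to homomorphisms from $H$ to $\Psi$. The reverse order ensures that adjacent edges cannot use the same constraint of $\Psi$.

\paragraph{The estimator.}
The \emph{core} of $H$ is the tree that remains after deleting the trails of the thin sources. Suppose for now that $m$ is known within a factor of two. Start with a supply of $O(m)$ full cells, one for each constraint that could be emitted. All other cells are empty. They include a cell $(y,e)$ for each new variable $y$ and each edge $e$ outside the core.

Process an emitted constraint $C$ with role $e$ as follows.
\begin{enumerate}
\item Suppose $e$ is outside the core. Let $y$ be the variable of $C$ at the live vertex of $e$. If $e$ is a source, move an unused supply cell to $(y,e)$. Otherwise move $(y',e')$ to $(y,e)$, where $e'$ is the predecessor of $e$ and $y'$ is the variable of $C$ at the old vertex.
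\item Suppose $e$ is in the core. For each predecessor $e'$ of $e$ outside the core, move $(y',e')$ to a new cell \emph{owned} by $C$, where $y'$ is the variable of $C$ at the shared vertex. Then apply one of three rules.
\begin{enumerate}
\item If $e$ is a source, toss a coin. Store $C$ and the outcome if the outcome is nonzero.
\item If $e$ has predecessors but none is in the core, then $e$ is a junction and $C$ owns at least two cells. Test two of them as a pair. Store $C$ and the outcome if the outcome is nonzero.
\item Otherwise, store $C$ provided that for every predecessor $e'$ in the core, a stored constraint with role $e'$ already contains the variable of $C$ at the shared vertex.
\end{enumerate}
\end{enumerate}
At the end, consider each connected component of stored constraints that has exactly one constraint for every core role. Test the untested cells that it owns in pairs, and test the last one alone if their number is odd. The component contributes the product of all its coin and test outcomes, including the stored ones. Let $Z$ be the sum of the contributions. Output $\theta^{-h}Z$.

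\subsection{Analysis of the correctness of the algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $X$ be the number of copies of $H$ in the emitted stream. Let $X'$ be the number of copies that share a variable with some further emitted constraint. Since degrees are bounded,
\[
\E X=\theta^h\hom(H,\Psi),\qquad \operatorname{Var}X=O(m),\qquad \E X'=O(\theta^{h+1}m),
\]
with constants independent of $\theta$.

Fix the emitted stream. This determines which owned cells are full, because no move depends on a coin or a test. By rule (c), each contributing component is a copy of the core. So $Z=\sum_\kappa Z_\kappa$, where $\kappa$ ranges over the $O(m)$ copies of the core. Here $Z_\kappa$ is a product of $t$ independent outcomes, multiplied by the indicator that $\kappa$ is a stored component. There are exactly $t$ outcomes, because each thick source gives a coin and each thin source gives a cell. The indicator depends only on which outcomes are nonzero.

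If $\kappa$ owns an empty cell, then one factor has a symmetric distribution, and $\E Z_\kappa=0$. If all its cells are full, then tracing their moves backwards extends $\kappa$ to a copy of $H$. If $\kappa$ is the core of a copy that touches no other emitted constraint, then all its cells are full and $Z_\kappa$ is simply the product of the outcomes. In that case $\E Z_\kappa=1$. In every case $|\E Z_\kappa|\le1$. Hence
\[
|\E Z-X|\le2X'.
\]
Each $Z_\kappa$ depends only on outcomes within a bounded distance of $\kappa$, so it is independent of all but $O(1)$ of the others. By \eqref{eq:test}, $\operatorname{Var}Z=O(mp^{-t})$.

Choose $\theta$ small, and then put $p=cm^{-1/t}$ for a large constant $c$. For large $m$, the inequalities of Markov and Chebyshev give the required accuracy. Streams of bounded length can be stored in full.

The expected number of registers is $O(pm)$. The same is true of the number of stored constraints, since each lies within distance $h$ of one stored by rule (a) or (b). Abort if either number exceeds a large constant times $pm$. As $m\le Dn$, the space is $O(n^{1-1/t}\log n)$.

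If $m$ is unknown, use one run for each power of two $m'$. Start it after $\delta'm'$ constraints, and discard it once more than $m'$ have arrived. Only $O(\log(1/\delta'))$ runs are active at once. At the end use the run with $m\le m'<2m$. The prefix that it skipped changes the count by $O(\delta'm)$, which is acceptable for a small constant $\delta'$.

For the classical statement, treat every source as thick. Then no cells are used, and the same analysis holds with $r$ in place of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detailed}, Part (1)]
The two sets are compact and disjoint. So there are finitely many coordinates $(H,B)$ and a $\delta>0$ such that any point of one set differs from any point of the other by more than $\delta$ in one of these coordinates. Estimate each of them within $\delta/4$ by applying Lemma~\ref{lem:count} to $\Psi^B$. A finite table, indexed by the rounded estimates, gives the answer. The classical bound follows from $r\le2t$.
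\end{proof}

\section{Streaming Space Lower Bounds for Max-CSP}\label{sec:lb}

\subsection{The Hidden Parity game}

Our game attaches one player to each edge of a pattern. Kallaugher, Kapralov and Price \cite{KKP18} used games of this kind, with simultaneous classical messages, to study subgraph counting.

\begin{definition}[Hidden Parity]
Let $H$ be a connected pattern with edges $e_1,\dots,e_h$ in this order. For each vertex $u$, choose an independent uniform permutation $\pi_u$ of $[N]$. For each $g\in[N]$ and each edge $e$, choose an independent uniform sign $x_{g,e}$. The player of edge $e$ receives the unordered signed matching
\[
\omega_e=\bigl\{\bigl((\pi_u(g))_{u\in e},\,x_{g,e}\bigr):g\in[N]\bigr\}.
\]
The players act once each, in order, and each passes $s\ge1$ qubits to the next. They may use shared randomness. The last player outputs a bit $b\in\{0,1\}$. The \emph{correlation} of the protocol is
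\[
\corr=\E\Bigl[b\sum_{g\in[N]}\prod_e x_{g,e}\Bigr].
\]
\end{definition}

\begin{theorem}\label{thm:game}
Let $s\le N$ and $p=s/N$. The following hold with constants that depend only on $H$.
\begin{enumerate}
\item If $H$ has $r$ sources, then $|\corr|=O(Np^{r/2})$.
\item If $H$ is a tree of rank $t\ge2$, then $|\corr|=O(\sqrt{Np^{\,t}})$.
\end{enumerate}
\end{theorem}

We assume this theorem for the rest of the section.

\subsection{The streaming lower bound from twins}

In a \emph{timed} instance, each constraint carries a time from a finite ordered set, and constraints that share a variable have different times. The times order the adjacent constraints, so sources and rank are defined. Write $\#(H,G)$ for the number of sets of constraints of $G$ that form a timed pattern isomorphic to $H$. Isomorphisms must preserve times.

\begin{definition}[Twins]
Timed instances $G$ and $G'$ are \emph{$t$-twins} if the following hold.
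\begin{enumerate}
\item Within each connected component of $G$ or $G'$, all times are distinct.
\item If $H$ is a connected timed pattern with $\#(H,G)\ne\#(H,G')$, then $H$ has at least $2t+2$ sources or is a tree of rank greater than $t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:hybrid}
Let $G,G'$ be $t$-twins of degree at most $D$, and let $\val(G')<\beta<\gamma<\val(G)$. Then $(\gamma,\beta)$-$\maxF$ in degree at most $D$ needs $\Omega(n^{1-1/(t+1)})$ qubits.
\end{lemma}

\begin{proof}
Let $\cQ$ be the finite set of isomorphism types of connected subpatterns of $G$ and $G'$. For a subpattern $J$, let $[J]\in\mathbb Z_{\ge0}^{\cQ}$ count its components of each type. A vector $\xi\in\mathbb Z_{\ge0}^{\cQ}$ describes a disjoint union of patterns. We turn it into a stream by naming its variables with a uniform injection into $[n]$ and sorting the constraints by time, with ties broken lexicographically.

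We add a random background $\zeta\in\mathbb Z_{\ge0}^{\cQ}$, which is the sum of the following independent vectors:
\begin{itemize}
\item for each $H\in\cQ$, a total of $N-1$ vectors $[J]$, where each $J$ keeps every edge of $H$ with probability $1/2$;
\item two uniform vectors $U,U'\in\{0,\dots,N-1\}^{\cQ}$.
\end{itemize}
Fix an $s$-qubit algorithm, and let $F(\xi)$ be its probability of accepting the stream of $\xi+\zeta$.

The background has $O(N)$ constraints. Let $M$ be a large enough constant multiple of $N$. Then $M[G]+\zeta$ always has value at least $\gamma$, and $M[G']+\zeta$ always has value at most $\beta$. Thus
\begin{equation}\label{eq:ends}
F(M[G])-F(M[G'])\ge1/3.
\end{equation}
We take $N$ to be a small constant fraction of $n$, so that all the variables below fit in $[n]$. We may assume $s\le N$.

Replace copies of $G$ by copies of $G'$ one at a time. In one step, let $\xi$ describe the $M-1$ unchanged copies, and define
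\[
\Delta(H)=\sum_{J\subseteq H}(-1)^{|H\setminus J|}F(\xi+[J]).
\]
Here $J$ ranges over sets of edges. By M\"obius inversion,
\begin{equation}\label{eq:mobius}
F(\xi+[G])-F(\xi+[G'])=\sum_H\bigl(\#(H,G)-\#(H,G')\bigr)\Delta(H).
\end{equation}
The sum is over a fixed finite set of nonempty timed patterns. We bound $\Delta(H)$ in two cases.

\emph{Disconnected patterns.} Write $H$ as a disjoint union of nonempty patterns $H_1$ and $H_2$. The signs $(-1)^{|H_i\setminus J_i|}$ sum to zero over $J_i\subseteq H_i$. So $\Delta(H)$ is a signed sum of the second differences
\[
F(\xi+y+y')-F(\xi+y)-F(\xi+y')+F(\xi),\qquad y=[J_1],\quad y'=[J_2].
\]
Shifting $U$ by $y$ changes its law by $O(1/N)$ in $\ell_1$ norm, and the same holds for $U'$ and $y'$. The second difference integrates a bounded function against the convolution of these two signed measures. Hence $|\Delta(H)|=O(1/N^2)$.

\emph{Connected patterns.} Let $H$ be connected with $h$ edges. Its times are distinct, so we can build a protocol for Hidden Parity on $H$. The players use shared randomness to sample everything in $\xi+\zeta$ except the $N-1$ random subpatterns of $H$. They give distinct uniform names in $[n]$ to the sampled variables and to the elements of $V(H)\times[N]$. The player of $e$ adds a constraint, with the predicate and time of $e$, for every tuple of $\omega_e$ that has sign $+1$. Each player runs the algorithm up to and including the time of its edge, and the last player finishes the stream.

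The indices $g=2,\dots,N$ supply the missing part of the background, and $g=1$ supplies a uniform $J\subseteq H$. Therefore
\[
\Delta(H)=2^h\E\Bigl[b\prod_ex_{1,e}\Bigr]=2^h\corr/N,
\]
where the second equality holds by symmetry among the indices.

Put $\lambda=N(s/N)^{t+1}$. By the definition of twins and Theorem~\ref{thm:game}, each connected $H$ with a nonzero coefficient in \eqref{eq:mobius} has $|\corr|=O(\lambda+\sqrt\lambda)$. Summing over the $M=O(N)$ steps and using \eqref{eq:ends}, we get $1/3\le O(1/N+\lambda+\sqrt\lambda)$. So $\lambda=\Omega(1)$, which is the claimed bound.
\end{proof}

\subsection{Constructing twins}

\begin{proposition}\label{prop:twins}
If $K^Y_\gamma(t,D)\cap K^N_\beta(t,D)\ne\emptyset$, then for every $\eps>0$ there are $t$-twins $G,G'$ with $\val(G)>\gamma-\eps$ and $\val(G')<\beta+\eps$.
\end{proposition}

Together with Lemma~\ref{lem:hybrid}, this proves Part (2) of Theorem~\ref{thm:detailed}. We prove the proposition in three steps.

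\paragraph{Step 1: A schedule that hides positions.}
We need an increasing random sequence whose subsequences do not reveal the positions they came from. Sequences with this property up to a small error are known; see Gravin, Sun and Tang \cite{GST23}. We need the property exactly, and we obtain it by allowing rare blanks.

\begin{lemma}\label{lem:schedule}
For all $\ell$ and $\eta>0$ there are an integer $T$ and a random sequence $\tau\in([T]\cup\{\bot\})^\ell$, with rational probabilities, such that:
\begin{enumerate}
\item the entries other than $\bot$ are strictly increasing;
\item $\Pr[\tau_i=\bot]\le\eta$ for every $i$;
\item for $I\subseteq[\ell]$, the law of the subsequence $\tau_I$ depends only on $|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a measure $\nu$ on sequences and a tuple $a\in[T]^{|I|}$, let $\nu_I(a)=\nu\{\tau_I=a\}$. Define the \emph{defect} of $\nu$ as $\sum_{|I|=|J|}\|\nu_I-\nu_J\|_1$. By the minimax theorem, the least defect of a probability measure on increasing sequences without blanks equals
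\[
\max_g\ \min_\tau\ \sum_{|I|=|J|}\bigl(g_{I,J}(\tau_I)-g_{I,J}(\tau_J)\bigr),
\]
where the functions $g_{I,J}$ take values in $[-1,1]$. Let $T$ be large in terms of $\ell$ and $\eta'>0$. For any $g$, Ramsey's theorem gives $\ell$ times on whose increasing subtuples each $g_{I,J}$ varies by at most $\eta'$. So some $\nu$ has defect at most $4^\ell\eta'$. Minimizing the defect is a rational linear program, so we may take $\nu$ rational.

Now correct $\nu$ in rounds $r=\ell-1,\dots,1$. In round $r$, for every $I$ of size $r$ and every increasing $a\in[T]^r$, add mass $\max_{|J|=r}\nu_J(a)-\nu_I(a)$ to the sequence that equals $a$ on $I$ and $\bot$ elsewhere. This makes all $\nu_I$ with $|I|=r$ equal, and it does not affect larger sets. The added mass is at most the current defect. The defect grows by a factor that depends only on $\ell$.

The total added mass is therefore $O_\ell(\eta')$, which is at most $\eta$ for small $\eta'$. Normalize the measure. Property (3) now holds for outcomes without blanks, and it extends to all outcomes by inclusion--exclusion.
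\end{proof}

The next lemma will show that an assignment gains little from knowing the schedule.

\begin{lemma}\label{lem:influence}
Let $\tau$ be as above, let $2\le d\le\ell$, and let $X\in[0,1]$ be jointly distributed with $\tau$. Put $h_i(a)=\E[X\mid\tau_i=a]$ and $\bar h=\frac1d\sum_{i\le d}h_i$. Then $\sum_{i\le d}\|h_i-\bar h\|_2^2\le4$, where norms are taken under the common law of the $\tau_i$.
\end{lemma}

\begin{proof}
Let $g_i=h_i-\bar h$ and $S=\sum_i\|g_i\|_2^2$. Put $Y=\sum_ig_i(\tau_i)$ and $Y'=\sum_ig_i(\tau_{d+1-i})$. Since $\sum_ig_i=0$, we have $S=\sum_i\langle g_i,h_i\rangle=\E[XY]$.

Write $[g,g']=\E[g(\tau_1)g'(\tau_2)]$. Property (3) gives
\[
\E Y^2+\E Y'^2=2S+2\sum_{i\ne j}[g_i,g_j]=2S-2\sum_i[g_i,g_i]\le4S.
\]
Hence $S^2\le\E Y^2\le4S$.
\end{proof}

\paragraph{Step 2: Rescheduling an instance.}

\begin{lemma}\label{lem:reschedule}
For all $D$ and $\eta\in(0,1/4)$ there are integers $B,T$, and a constant $c_H$ for each timed tree $H$ with times in $[T]$, with the following property. Let $\Psi$ have $m$ constraints and degree at most $D$, and let $L$ be any integer. For all large multiples $R$ of a fixed integer, there is a timed instance $\Psi_R$ with times in $[T]$ and at least $Rm/2$ constraints such that:
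\begin{enumerate}
\item $|\val(\Psi_R)-\val(\Psi)|\le5\eta$;
\item every connected subpattern of $\Psi_R$ with at most $L$ edges is a tree;
\item for each timed tree $H$ with at most $L$ edges, $\#(H,\Psi_R)=c_HR\hom(H,\Psi^B)+o(R)$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $B\ge16k^2q^2/\eta^2$, and take $\tau$ from Lemma~\ref{lem:schedule} with $\ell=DB$. Write $w(a)$ for the probability that a given subsequence of $\tau$ equals the tuple $a$. Drop isolated variables. Each variable $v$ then has degree $d_v\in[B,DB]$ in $\Psi^B$.

Make $R$ copies of each variable, and label them with sequences in the exact proportions of the law of $\tau$. Consider a constraint $C$ of $\Psi^B$ on $(v_1,\dots,v_k)$, and suppose it is the $i_j$-th constraint containing $v_j$. For each $a\in[T]\cup\{\bot\}$, exactly $Rw(a)$ copies of $v_j$ have $\tau_{i_j}=a$. Join these $k$ sets by an independent uniform perfect matching. Give each of its tuples the predicate of $C$ and the time $a$. Call the result $\Psi^*$. It has $RBm$ constraints.

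\emph{The value.} Copying an assignment shows that $\val(\Psi^*)\ge\val(\Psi)$. For the upper bound,fix an assignment to $\Psi^*$ before the matchings are drawn. Let $h_{v,i}(a)$ be the distribution of its values on the copies of $v$ with $\tau_i=a$. Extend each predicate multilinearly to distributions. The expected satisfied fraction is then
\[
\E_C\E_{a\sim w}f_C\bigl(h_{v_1,i_1}(a),\dots,h_{v_k,i_k}(a)\bigr).
\]
Replace each $h_{v,i}$ by its average $\bar h_v$ over $i\le d_v$. For each $a$, the distributions $\bar h_v(a)$ define a random assignment to $\Psi$, so the new expression is at most $\val(\Psi)$. Applying Lemma~\ref{lem:influence} to each symbol of $[q]$, and then Cauchy--Schwarz, bounds the cost of the replacement by
\[
\frac1{Bm}\sum_v\sum_{i\le d_v}\E_a\|h_{v,i}(a)-\bar h_v(a)\|_1
\le\frac1{Bm}\sum_v2q\sqrt{d_v}\le\frac{2qk}{\sqrt B}\le\frac\eta2.
\]
By Lemma~\ref{lem:azuma}, the satisfied fraction exceeds its mean by more than $\eta$ with probability at most $2\exp(-\eta^2RBm/(8k))$. There are at most $q^{kmR}$ assignments. By the choice of $B$, we have $\val(\Psi^*)\le\val(\Psi)+2\eta$ with probability $1-o(1)$.

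Form $\Psi_R$ by deleting the constraints with time $\bot$, and those that lie on a cycle of the incidence graph with at most $L$ constraints. The first kind make up at most an $\eta$ fraction. The expected number of the second kind is $O(1)$, because each matching has size $\Theta(R)$, and so a walk of bounded length closes up with probability $O(1/R)$. Thus (1), (2) and the size bound hold with probability $1-o(1)$. By Lemma~\ref{lem:schedule}(1), the constraints at each copy of a variable have distinct times, in the same order as in $\Psi^B$.

\emph{The counts.} By the last sentence, a time-preserving embedding of $H$ projects to a homomorphism from $H$ to $\Psi^B$. Fix such a homomorphism. Let $a_e$ be the time of the edge $e$, and let $a_u$ be the increasing tuple of times at the vertex $u$. By Lemma~\ref{lem:schedule}(3), there are exactly $Rw(a_u)$ possible images of $u$, \emph{whichever homomorphism was fixed}. Each edge is present with probability $(1+o(1))(Rw(a_e))^{1-k}$, also conditionally on the other edges. A tree with $h$ edges has $1+(k-1)h$ vertices. So the expected number of embeddings over this homomorphism is
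\[
R\prod_uw(a_u)\prod_ew(a_e)^{1-k}+o(R),
\]
or zero if some $w(a_e)$ vanishes. The coefficient of $R$ depends only on $H$. Dividing it by the number of automorphisms of $H$ defines $c_H$.

One transposition or one deleted constraint changes each count by $O(1)$. So (3) holds with probability $1-o(1)$, by Lemma~\ref{lem:azuma}.
\end{proof}

\paragraph{Step 3: Making the counts equal.}

\begin{proof}[Proof of Proposition~\ref{prop:twins}]
We may assume $\eps<1$. Apply Lemma~\ref{lem:reschedule} with $\eta=\eps/10$. In a pattern with times in $[T]$, every edge meets fewer than $kT$ others, and every edge is reached from a source along a path of increasing times. So a pattern with at most $2t+1$ sources has at most $L=(2t+1)(kT)^T$ edges. In particular, the set $\cP$ of timed trees with times in $[T]$ and rank at most $t$ is finite.

Let $\delta>0$ be small in terms of all the parameters chosen so far. By hypothesis there are instances $\Psi,\Psi'$ of degree at most $D$, with $\val(\Psi)\ge\gamma$ and $\val(\Psi')\le\beta$, whose statistics differ by at most $\delta$ in every coordinate $(H,B)$ with $H\in\cP$. Let them have $m$ and $m'$ constraints. Choose large $R,R'$ with $Rm=R'm'$. Then
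\[
z_H:=\#(H,\Psi'_{R'})-\#(H,\Psi_R)=O(\delta Rm)\qquad\text{for all }H\in\cP,
\]
with a constant independent of $\delta$, $\Psi$ and $\Psi'$.

Order $\cP$ by number of edges. The matrix $(\#(H,J))_{H,J\in\cP}$ is triangular with unit diagonal. So the system $\sum_J\#(H,J)y_J=z_H$ has an integer solution with $y_J=O(\delta Rm)$. When $y_J>0$, add $y_J$ disjoint copies of $J$ to $\Psi_R$. When $y_J<0$, add $-y_J$ disjoint copies of $J$ to $\Psi'_{R'}$. Call the results $G_0$ and $G_0'$.

These instances have equal counts for every $H\in\cP$. Every connected subpattern of either one with at most $2t+1$ sources is a tree. Hence they satisfy condition (2) for twins. For small $\delta$ we also have $\val(G_0)>\gamma-\eps$ and $\val(G_0')<\beta+\eps$.

It remains to make times distinct within components. Single edges lie in $\cP$, so $G_0$ and $G_0'$ have the same number $m_0$ of constraints. For each bijection $\sigma$ from the constraints of $G_0$ to $[m_0]$, take a copy of $G_0$ in which a constraint $C$ of time $a$ has the new time $(a,\sigma(C))$. Order the new times lexicographically. Let $G$ be the disjoint union of these copies, and define $G'$ in the same way.

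This preserves values and the order of adjacent constraints, and it gives condition (1). Consider a connected pattern with new times. Its count in $G$ equals the count of the underlying pattern in $G_0$, multiplied by a factor that depends only on the pattern and on $m_0$. The same holds for $G'$, so condition (2) is preserved.
\end{proof}

\section{Communication Lower Bound: Patterns with Many Sources}\label{sec:many}

The goal of this section is to show that each source costs a factor $O(\sqrt p)$. The argument allows cycles.

\begin{proof}[Proof of Theorem~\ref{thm:game}, Part (1)]
Let $(\Phi_x)_{x\in\{-1,1\}^N}$ be channels on $s$ qubits, and let $\sigma$ be Hermitian. Choose Hermitian contractions $O_i$ that attain the trace norms below. By Lemma~\ref{lem:khintchine},
\begin{equation}\label{eq:levelone}
\frac1N\sum_i\Bigl\|\E_x[x_i\Phi_x(\sigma)]\Bigr\|_1
=\frac1N\E_x\tr\Bigl(\Phi_x(\sigma)\sum_ix_iO_i\Bigr)
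\le O(\sqrt p)\,\|\sigma\|_1.
\end{equation}

Fix the shared randomness, and let $\rho_j$ be the state after player $j$. Define
\[
\sigma_j=\E_x[x_{1,e_1}\cdots x_{1,e_j}\,\rho_j],
\]
where only the signs are averaged. This operator is a function of the permutations at the vertices of $e_1,\dots,e_j$. We always have $\|\sigma_j\|_1\le\|\sigma_{j-1}\|_1$.

Suppose that $e_j$ is a source. Condition on the permutations at the vertices of earlier edges, and on the unsigned matching of $e_j$. This fixes $\sigma_{j-1}$. Since $e_j$ has no old vertex, the tuple with index $g=1$ is still uniform among the $N$ tuples of the matching. So \eqref{eq:levelone} gives $\E\|\sigma_j\|_1\le O(\sqrt p)\E\|\sigma_{j-1}\|_1$.

By symmetry among the indices, $|\corr|\le N\E\|\sigma_h\|_1=O(Np^{r/2})$.
\end{proof}

\section{Communication Lower Bound: Trees}\label{sec:trees}

The bound of the previous section does not distinguish thin sources from thick ones, and it loses when the number of thin sources is odd. We now prove the tight bound.

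\subsection{Recording the input of a channel}

Let $\Sigma$ be a finite set, let $z$ be uniform in $\Sigma^N$, and let $\cH=L^2(\Sigma^N)$. Let $E_i$ be the projection on $\cH$ that averages over $z_i$, and let $Q_i=I-E_i$. These projections commute. We think of $Q_i$ as saying that coordinate $i$ is recorded. Let $\cH_{\le2s}$ be the subspace on which $\sum_iQ_i\le2s$, that is, the span of functions of at most $2s$ coordinates. Let $\cL$ be the span of functions of one coordinate, regarded as multiplication operators on $\cH$.

\begin{lemma}[Recording lemma]\label{lem:record}
Let $(\Lambda_z)_{z\in\Sigma^N}$ be adjoints of channels on $s$ qubits, and let $d=2^s$. There are a Hilbert space $\mathcal E$ and operators $V,W:\C^d\to\C^d\otimes\cH_{\le2s}\otimes\mathcal E$, of norm at most $\sqrt2$, such that
\[
\E_z[f(z)\Lambda_z(O)]=V^\dagger(O\otimes f\otimes I)W\qquad\text{for all }f\in\cL,\ O\in M_d.
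\]
\end{lemma}

The viewpoint comes from Zhandry's recording of quantum queries \cite{Zha19}, although here the channel may depend arbitrarily on all of $z$. Bounding matrix moments by operators on a Fock space is familiar from noncommutative Khintchine inequalities; see \cite{Buc01}.

\begin{proof}
Let $P$ project onto $\cH_{\le2s}$. Take $Y\in M_{d^2}\otimes\cL$. We may view $Y$ as a matrix-valued function of $z$, or as an operator on $\C^{d^2}\otimes\cH$. Put $\widehat Y=(I\otimes P)Y(I\otimes P)$.

Multiplying by an element of $\cL$ raises the number of coordinates by at most one. So the first $2s$ multiplications applied to the constant function $\mathbf 1$ stay inside $\cH_{\le2s}$. Hence
\[
\E_z\tr\bigl[(Y(z)^\dagger Y(z))^s\bigr]
=\sum_{a\le d^2}\bigl\langle a\otimes\mathbf 1,\,(\widehat Y^\dagger\widehat Y)^s\,a\otimes\mathbf 1\bigr\rangle
\le d^2\|\widehat Y\|^{2s}.
\]
Taking $2s$-th roots gives $\E_z\|Y(z)\|\le2\|\widehat Y\|$.

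Define $\Theta(O\otimes PfP)=\E_z[f(z)\Lambda_z(O)]$ and extend linearly. This is well defined because $PfP\mathbf 1=f$. Each map $\mathrm{id}_{M_d}\otimes\Lambda_z$ is a contraction, so
\[
\|(\mathrm{id}_{M_d}\otimes\Theta)(\widehat Y)\|\le\E_z\|Y(z)\|\le2\|\widehat Y\|.
\]
Now apply Theorem~\ref{thm:cb}.
\end{proof}

\subsection{The three modes of a source}

We apply the lemma with $\Sigma=J\times\{-1,1\}$ for a finite set $J$. Write $z_i=(j_i,x_i)$ and $f_{ij}(z)=x_i\mathbf 1[j_i=j]$. This function has mean zero, so $E_if_{ij}E_i=0$ and
\begin{equation}\label{eq:modes}
f_{ij}=f^0_{ij}+f^-_{ij}+f^+_{ij},\qquad
f^0_{ij}=Q_if_{ij}Q_i,\quad f^-_{ij}=E_if_{ij}Q_i,\quad f^+_{ij}=Q_if_{ij}E_i.
\end{equation}
We call $0$, $-$ and $+$ the \emph{modes}. Taking adjoints fixes mode $0$ and exchanges the other two.

\begin{lemma}\label{lem:modes}
Let $\psi$ be a unit vector in the tensor product of $\cH_{\le2s}$ with any Hilbert space. Then
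\[
\sum_{i,j}\|f^0_{ij}\psi\|^2\le2s,\qquad
\sum_{i,j}\|f^-_{ij}\psi\|^2\le\frac{2s}{|J|},\qquad
\sum_{i,j}\|f^+_{ij}\psi\|^2\le N.
\]
\end{lemma}

\begin{proof}
We have $\sum_jf_{ij}^2=1$. So the first sum is at most $\sum_i\|Q_i\psi\|^2\le2s$, and the third is at most $\sum_i\|E_i\psi\|^2\le N$.

On the $i$-th tensor factor of $\cH$, the operator $f_{ij}E_if_{ij}$ is the rank-one operator $|f_{ij}\rangle\langle f_{ij}|$. For fixed $i$, the functions $f_{ij}$ are orthogonal and have squared norm $1/|J|$. Hence $\sum_jf_{ij}E_if_{ij}\preceq I/|J|$. The second sum is therefore at most $\sum_i\|Q_i\psi\|^2/|J|$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:game}, Part (2)]
Fix the shared randomness. Let $H$ have $c_1$ thin sources and $c_2$ thick sources. Since $H$ is a tree, the inputs $\omega_e$ are independent uniform signed perfect matchings.

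\paragraph{Step 1: Removing the trails of thick sources.}
Fix the inputs along the trail of a thick source. The trail meets the rest of $H$ at one vertex $u$ of the final edge $e$ of the walk. The product of signs along the trail is now a known function of the index at $u$. The player of $e$ can absorb this function into its own signs, which does not change their distribution. The channels of the fixed players can be applied by the remaining players.

By averaging over the fixed inputs, it suffices to treat the tree with these trails deleted. In that tree, $c_1$ sources have exactly one live vertex, and the other $c_2$ sources have at least two. We keep calling them thin and thick, and we write $e_1,\dots,e_h$ for the remaining edges.

\paragraph{Step 2: Factoring each player.}
For a tuple $g\in[N]^e$, let $\chi_g(\omega_e)$ be the sign of $g$ if $g$ lies in the matching, and $0$ otherwise. The sum in the definition of $\corr$ equals $\sum_\phi\prod_e\chi_{\phi(e)}(\omega_e)$, where $\phi$ ranges over $[N]^{V(H)}$.

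Let $\Lambda^e_\omega$ be the adjoint of the channel that the player of $e$ applies on input $\omega$. We may assume that the initial state is $|0\rangle$, and that the output is obtained by measuring a fixed projection $O$. Then
\begin{equation}\label{eq:corr}
\corr=\sum_\phi\bigl\langle0\big|\,\Theta^{e_1}_{\phi(e_1)}\circ\dots\circ\Theta^{e_h}_{\phi(e_h)}(O)\,\big|0\bigr\rangle,
\qquad \Theta^e_g=\E_\omega[\chi_g(\omega)\Lambda^e_\omega].
\end{equation}

First suppose that $e$ is not a source. Write $\Lambda^e_\omega(X)=U_\omega^\dagger(X\otimes I)U_\omega$. Let $V_e=W_e$ be the isometry that sends a vector $\xi$ to the function $\omega\mapsto U_\omega\xi$. Then
\[
\Theta^e_g(X)=V_e^\dagger(X\otimes\chi_g\otimes I)W_e.
\]
The functions $\chi_g$ are orthogonal and have squared norm $N^{1-k}$. So for any vectors $\xi_g$, which may include further registers,
\begin{equation}\label{eq:orth}
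\Bigl\|\sum_g\chi_gW_e\xi_g\Bigr\|^2=\E_\omega\Bigl\|\sum_g\chi_g(\omega)\xi_g\Bigr\|^2=N^{1-k}\sum_g\|\xi_g\|^2.
\end{equation}

Next suppose that $e$ is a source with $\ell$ live vertices. Its other vertices lie in no other edge, so we may sum over them inside $\Theta^e$. This amounts to giving the player only the projection of its matching to the live vertices, and averaging its channel over the rest. Write a tuple of the projected matching as $(i,j)\in[N]\times J$, where $J=[N]^{\ell-1}$.

To obtain independent coordinates, we build a signed matching from a uniform $z\in(J\times\{-1,1\})^N$. Call $i$ \emph{good} if, in each of the $\ell-1$ positions, $j_i$ differs from every other $j_{i'}$. Keep the tuple $(i,j_i)$ with sign $x_i$ for each good $i$. Complete these tuples uniformly to a perfect matching $\omega$, using fresh signs. Put $\Lambda'_z=\E[\Lambda^e_\omega\mid z]$.

If $i$ is not good, then $x_i$ has no effect on $\omega$. If $i$ is good, then $f_{ij}(z)=\chi_{(i,j)}(\omega)$. Conditioned on $i$ being good, $\omega$ is uniform, by symmetry under permutations of $[N]$ in each of the $\ell-1$ positions. Therefore
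\[
\E_z[f_{ij}(z)\Lambda'_z]=\kappa\,\Theta^e_{(i,j)},\qquad
\kappa=\Pr[i\text{ is good}]=(1-1/N)^{(N-1)(\ell-1)}\ge\exp(-k).
\]
Apply Lemma~\ref{lem:record} to $\Lambda'$ and rescale. We obtain operators $V_e,W_e$ of norm $O(1)$, which record at most $2s$ coordinates, such that
\[
\Theta^e_{(i,j)}(X)=V_e^\dagger(X\otimes f_{ij}\otimes I)W_e.
\]

Each $V_e$ and $W_e$ acts on the memory and creates registers that no later player touches. Put $\psi=W_{e_h}\cdots W_{e_1}|0\rangle$ and $\psi'=V_{e_h}\cdots V_{e_1}|0\rangle$. Both vectors have norm $O(1)$. Substitute the factorizations into \eqref{eq:corr}, and expand each source by \eqref{eq:modes}. This gives
\begin{equation}\label{eq:expand}
\corr=\sum_\nu\bigl\langle\psi',(O\otimes S_\nu)\psi\bigr\rangle,\qquad
S_\nu=\sum_\phi\ \bigotimes_{e\text{ a source}}f^{\nu(e)}_{\phi(e)}\ \otimes\bigotimes_{e\text{ not a source}}\chi_{\phi(e)}.
\end{equation}
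Here $\nu$ assigns a mode to every source, and $\phi$ no longer includes the vertices that were summed inside the sources.

\paragraph{Step 3: A second-moment bound.}
Give each source a weight according to its kind and its mode:
\[
\begin{array}{c|ccc}
&0&-&+\\\hline
\text{thin}&1&1&0\\
\text{thick}&1&2&0
\end{array}
\]
Let $K(\nu)$ be the total weight. We claim that
\begin{equation}\label{eq:second}
\|S_\nu\psi\|^2=O\bigl(Np^{K(\nu)}\bigr).
\end{equation}

Let $L_a$ be the set of vertices that lie both in one of $e_1,\dots,e_a$ and in a later edge. For $\phi\in[N]^{L_a}$, define vectors by $\psi_0=|0\rangle$ and
\[
\psi_a(\phi)=\sum F_{\phi(e_a)}\,W_{e_a}\,\psi_{a-1}(\phi|_{L_{a-1}}).
\]
Here $F_{\phi(e_a)}$ is the factor of $S_\nu$ that belongs to $e_a$. If $e_a$ is not a source, the sum runs over all extensions of $\phi$ to the vertices of $e_a$ that are not live. If $e_a$ is a source, the sum has a single term. We have $\psi_h=S_\nu\psi$. Put $A_a=\sum_\phi\|\psi_a(\phi)\|^2$, and let $\old(e)$ be the number of old vertices of $e$.

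Suppose that $e_a$ is not a source. Different terms of the sum have different tuples $\phi(e_a)$, so \eqref{eq:orth} applies. The vector $\psi_{a-1}$ does not depend on the $k-\old(e_a)$ vertices that are not old. Hence
\[
A_a=N^{1-k}N^{k-\old(e_a)}A_{a-1}=N^{1-\old(e_a)}A_{a-1}.
\]

Suppose that $e_a$ is a source of weight $w$. Then $L_a$ is the disjoint union of $L_{a-1}$ and the live vertices of $e_a$. Lemma~\ref{lem:modes} gives
\[
A_a\le O(Np^w)\,A_{a-1}=O(p^w)\,N^{1-\old(e_a)}A_{a-1}.
\]
For a thick source in mode $-$, this uses $|J|\ge N$ and $s/N\le Np^2$.

A tree with $h$ edges has $1+(k-1)h$ vertices, so $\sum_e\old(e)=kh-|V(H)|=h-1$. The powers of $N$ therefore multiply to $N$. This proves \eqref{eq:second}.

\paragraph{Step 4: Choosing the better side.}
Let $\nu^*$ be obtained from $\nu$ by exchanging the modes $+$ and $-$, so that $S_\nu^\dagger=S_{\nu^*}$. Step 3 applies equally to $\psi'$. Thus
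\[
\bigl|\langle\psi',(O\otimes S_\nu)\psi\rangle\bigr|
\le O(1)\cdot\min\bigl\{\|S_\nu\psi\|,\|S_{\nu^*}\psi'\|\bigr\}
=O\Bigl(\sqrt{Np^{\max\{K(\nu),K(\nu^*)\}}}\Bigr).
\]
By the table, $K(\nu)+K(\nu^*)\ge c_1+2c_2$. Both terms are integers, so the larger is at least $c_2+\lceil c_1/2\rceil=t$. Summing over the $3^{c_1+c_2}$ choices of $\nu$ in \eqref{eq:expand} completes the proof.
\end{proof}

\end{document}
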